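\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\ff}{\hat f}
\newcommand{\eps}{\varepsilon}
\newcommand{\cube}{\{-1,1\}^n}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\JInf}{JInf}
\DeclareMathOperator{\MaxInf}{MaxInf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}

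\title{Optimal constants in the KKL theorem for sets of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the asymptotically optimal constants in Przyby\l owski's extension of the Kahn--Kalai--Linial theorem. For fixed $d$, every Boolean function $f$ of $n$ variables has a $d$-set of T-influence at least $(1-o(1))\bW^{\geq d}(f)\big(\frac{d\log_2 n}{2n}\big)^d$, and a $d$-set of joint influence at least $4^{d-1}$ times this quantity. Explicit examples attain both bounds.

For $d=1$ this gives the optimal constant in the KKL theorem itself, and in this case we also find the optimal dependence on the mean of $f$. In particular, every balanced function has a variable of influence at least $(1-o(1))\frac{\ln n}{n}$, so the tribes of Ben-Or and Linial are asymptotically extremal.
\end{abstract}

\maketitle

\section{Introduction}

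Let $\mu$ be the uniform measure on $\cube$ and let $f\colon\cube\to\{-1,1\}$ be a Boolean function. The \emph{influence} $\Inf_i(f)$ is the probability that flipping the $i$-th bit of a random input changes the value of $f$. Kahn, Kalai and Linial \cite{KKL} proved that some bit has influence at least $c\Var(f)\frac{\ln n}{n}$, for a universal $c>0$. The order of this bound is correct, since in the nearly balanced \emph{tribes} function of Ben-Or and Linial \cite{BL} all influences are $(1+o(1))\frac{\ln n}{n}$.

We consider two notions of influence for a set $\bi\subseteq[n]$ of variables. The \emph{T-influence} of Tal \cite{Tal} is defined through the Fourier--Walsh coefficients by
\[
\Inf_\bi(f):=\sum_{\bj\supseteq\bi}\ff(\bj)^2 .
\]
The \emph{joint influence} $\JInf_\bi(f)$ of Przyby\l owski \cite{P} is the probability that fixing the variables outside $\bi$ at random leaves a function which depends on every variable of $\bi$. Both equal $\Inf_i(f)$ when $\bi=\{i\}$. Write $\bW^{\geq d}(f)=\sum_{|\bj|\geq d}\ff(\bj)^2$ and $\MaxInf_d(f)=\max_{|\bi|=d}\Inf_\bi(f)$. Building on work of Tanguy \cite{Tan} and Oleszkiewicz \cite{Ol} on pairs of variables, Przyby\l owski proved the following.

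\begin{theorem}[\cite{P}]\label{thm:P}
For $n\geq d\geq1$ and every Boolean $f$ on $\cube$, some $d$-set $\bi$ satisfies
\[
\JInf_\bi(f)\geq\Inf_\bi(f)\geq\frac1{10}\bW^{\geq d}(f)\Big(\frac{\ln n}{n}\Big)^d .
\]
\end{theorem}

His \emph{hypertribes}, a construction suggested by Keevash, show that this is sharp up to a factor depending on $d$.

\subsection{Known constants}
Let $c_d$ be the supremum of the constants which can replace $\frac1{10}$ in Theorem~\ref{thm:P} for all large $n$. The proof in \cite{P} gives $c_d\geq2(d/4)^d$. The higher-order Falik--Samorodnitsky inequality of Han and Li \cite{HL} gives $c_d\geq d!/2^d$. A quantum version of Theorem~\ref{thm:P} is due to Blecher, Gao and Xu \cite{BGX}.

To our knowledge $c_d$ was not known for any $d$. For $d=1$ the known bounds were $\frac12\leq c_1\leq\frac1{2\ln2}$, see \cite{KKL,FS}. The upper bound comes from very unbalanced tribes, and a conjecture of Falik and Samorodnitsky \cite{FS} predicts that it is the truth. For balanced functions the known range was from $\frac12$ to $1$.

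\subsection{Main results}
Our first two theorems show that $c_d=\big(\frac{d}{2\ln2}\big)^d$ for every $d$, and give the corresponding constant for the joint influence. All $o(1)$ terms are uniform in $f$.

\begin{theorem}\label{thm:main}
Fix $d\geq1$ and let $n\to\infty$. Every Boolean $f$ on $\cube$ satisfies
\begin{align*}
\max_{|\bi|=d}\Inf_\bi(f)&\geq(1-o(1))\,\bW^{\geq d}(f)\Big(\frac{d\log_2n}{2n}\Big)^d,\\
\max_{|\bi|=d}\JInf_\bi(f)&\geq(1-o(1))\,\frac14\bW^{\geq d}(f)\Big(\frac{2d\log_2n}{n}\Big)^d.
\end{align*}
\end{theorem}

\begin{theorem}\label{thm:sharp}
Fix $d\geq1$. For all large $n$ there is a Boolean function on $\cube$, with $\bW^{\geq d}>0$, which attains both bounds of Theorem~\ref{thm:main} up to a factor $1+o(1)$.
\end{theorem}

These examples are nearly constant, so one may ask for more when the mean is prescribed. For single variables we answer this too. Put $p(f):=\max\{\PP(f=1),\PP(f=-1)\}$.

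\begin{theorem}\label{thm:mean}
As $n\to\infty$, every Boolean $f$ on $\cube$ satisfies, with $p=p(f)$,
\[
\max_i\Inf_i(f)\geq(2-o(1))\,p\ln\frac1p\cdot\frac{\log_2n}{n}.
\]
This is asymptotically attained for every fixed $p\in[\frac12,1)$. In particular, the least possible maximal influence of a balanced function is $(1+o(1))\frac{\ln n}{n}$.
\end{theorem}

Both lower bounds follow from a statement which does not involve $n$.

\begin{theorem}\label{thm:free}
Fix $d\geq1$ and let $k\to\infty$. Every Boolean $f$ with $\MaxInf_d(f)\leq2^{-k}$ satisfies
\begin{align}
d!\sum_{|\bi|=d}\Inf_\bi(f)&\geq(1-o(1))\,\bW^{\geq d}(f)\,(k/2)^d,\label{eq:A}\\
d!\sum_{|\bi|=d}\JInf_\bi(f)&\geq(1-o(1))\,\tfrac14\bW^{\geq d}(f)\,(2k)^d.\label{eq:B}
\end{align}
If $d=1$, then moreover, with $p=p(f)$,
\begin{equation}\label{eq:C}
\sum_i\Inf_i(f)\geq(2-o(1))\,k\,p\ln(1/p).
\end{equation}
\end{theorem}

The proof also gives the conjecture of Falik and Samorodnitsky up to a factor $1-o(1)$, see Remark~\ref{rem:FS}. Unlike Theorem~\ref{thm:P}, our results are asymptotic and concern fixed $d$. For $d\geq2$ we do not determine the optimal bound at a prescribed mean.

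The idea is to imitate tribes. If the input of a tribes function is revealed one whole tribe at a time, then the conditional mean moves by rare jumps, and for these the edge-isoperimetric inequality is sharp. In Section~\ref{sec:iso} we show that after a random restriction the variables of any function with small influences can be grouped and revealed in this way. Section~\ref{sec:sparse} supplies the hypothesis needed there, by an $L^q$ analogue of the integral formula for $\bW^{\geq d}$ in \cite{P}. The lower bounds are deduced in Section~\ref{sec:proof} and the examples are in Section~\ref{sec:ex}.

Martingales and random restrictions were used earlier to prove the KKL theorem in \cite{FS} and \cite{KKKMS}. Our choice of the restriction in Proposition~\ref{prop:scale} is a variant of the known principle that conditioning on random coordinates removes correlations, see e.g.\ \cite{RT}.

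\section{Notations}

Bold letters denote subsets of $[n]$, and $[n]_r$ is the family of $r$-element subsets. The total influence is $\Inf(f)=\sum_i\Inf_i(f)$. For a real function $g$ on the cube let
\[
\partial_ig(x)=\tfrac12\big(g(x^{i\to+1})-g(x^{i\to-1})\big),\qquad
\partial_\bi=\prod_{i\in\bi}\partial_i .
\]
The noise operator $T_\rho$ multiplies $\hat g(\bj)$ by $\rho^{|\bj|}$.

For $J\subseteq[n]$, the \emph{fibre} of $x$ is the subcube of points which agree with $x$ outside $J$, and $E_Jg(x)$ is the average of $g$ over this fibre. We abbreviate $E_{\{i\}}$ to $E_i$. By $J_s$ we denote a random subset of $[n]$, independent of the input, which contains each element independently with probability $s$. The symbol $\EX$ averages over the input and all auxiliary randomness. Relative entropy $\KL$ is taken with natural logarithms.

In Sections~\ref{sec:sparse}--\ref{sec:proof}, $f$ runs through a sequence of Boolean functions on cubes of arbitrary dimensions, while $k\to\infty$. We put $\ell:=\log_2k$.

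\section{Basics of harmonic analysis}

\subsection{Derivatives and standard inequalities}
For Boolean $f$ and non-empty $\bi$ let $B_\bi:=\{\partial_\bi f\neq0\}$. We have $\Inf_\bi(f)=\EX(\partial_\bi f)^2$, $|\partial_\bi f|\leq1$ and, by \cite[Section 3]{P},
\begin{equation}\label{eq:compare}
4^{1-|\bi|}\mu(B_\bi)\leq\Inf_\bi(f)\leq\mu(B_\bi)\leq\JInf_\bi(f).
\end{equation}
If $\partial_\bi f$ vanishes at exactly one end of an edge in direction $i$, then $\partial_i\partial_\bi f\neq0$ on that edge. Hence
\begin{equation}\label{eq:boundary}
|\partial_i\one_{B_\bi}|\leq\tfrac12\one_{B_{\bi\cup\{i\}}}\quad(i\notin\bi),
\qquad \partial_i\one_{B_\bi}=0\quad(i\in\bi).
\end{equation}
We use the Poincar\'e, log-Sobolev and edge-isoperimetric inequalities (see \cite{OD}) in the forms
\begin{gather*}
\Var g\leq\sum_i\EX(\partial_ig)^2,\qquad \EX|g-\EX g|\leq\sum_i\EX|\partial_ig|,\\
\Ent(g^2)\leq2\sum_i\EX(\partial_ig)^2,\qquad
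\mu(A)\log_2\frac1{\mu(A)}\leq\sum_i\EX|\partial_i\one_A|.
\end{gather*}
The next statement combines the Kindler--Safra theorem \cite{KS} (see also \cite{KK}) with the fact that a Boolean function of degree less than $d$ depends on at most $d2^d$ variables \cite{NS}.

\begin{theorem}\label{thm:KS}
For every $d\geq1$ there is $C_d$ with the following property. For every Boolean $f$, some Boolean $g$ depending on at most $d2^d$ variables satisfies $\|f-g\|_2^2\leq C_d\bW^{\geq d}(f)$.
\end{theorem}

\subsection{Random restrictions}
For any real function $\psi$ of subsets of $[n]$, Russo's formula reads
\begin{equation}\label{eq:russo}
\frac{d}{ds}\EX\psi(J_s)=\sum_i\EX\big[\psi(J_s\cup\{i\})-\psi(J_s\setminus\{i\})\big].
\end{equation}
For $q\in[1,2]$ and $|a|\leq1$ put
\[
\psi_q(a):=\frac{(1+a)^q+(1-a)^q}2-1=q(q-1)\sum_{j\geq1}\frac{(2-q)\cdots(2j-1-q)}{(2j)!}\,a^{2j},
\]
where the product is empty for $j=1$. The coefficients are non-negative and $\psi_q(1)\leq1$, so $\psi_q(a)\leq a^2\leq|a|^q$.

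The following is a form of hypercontractivity for the erasure channel, see \cite{NW} and \cite{EWW}. We include the short proof.

\begin{lemma}\label{lem:hyper}
If $0\leq g\leq1$ and $\eta\in(0,1]$, then $\EX(E_{J_s}g)^{1+\eta}\leq(\EX g)^{1+s\eta/(1+\eta)}$.
\end{lemma}

\begin{proof}
Let $q=1+\eta$ and $p=1+(1-s)\eta$. Comparing the series termwise gives $(1-s)\psi_q\leq\frac qp\psi_p$, hence $1+(1-s)\psi_q\leq(1+\psi_p)^{q/p}$. This is the case $n=1$ of the inequality $\EX(E_{J_s}g)^q\leq\|g\|_p^q$ for $g\geq0$. As $p\leq q$, it tensorises in the usual way by Minkowski's inequality. Finally, $\|g\|_p^q\leq(\EX g)^{q/p}$ and $q/p\geq1+s\eta/(1+\eta)$.
\end{proof}

\subsection{Nearly product measures}
Let $\nu$ be a probability measure on a cube, with mean vector $a$. Let $\pi$ be the product measure with the same mean vector, and put $\Gamma(\nu):=\KL(\nu\|\pi)$. Passing to a marginal does not increase $\Gamma$. We have
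\begin{equation}\label{eq:KL}
\KL(\nu\|\mu)=\Gamma(\nu)+\sum_i\phi(a_i),
\end{equation}
where $\phi(a)=\frac12\big((1+a)\ln(1+a)+(1-a)\ln(1-a)\big)$ lies in $[a^2/2,a^2]$.

\begin{lemma}\label{lem:close}
If $\nu'\leq\kappa\nu$ is a probability measure with mean vector $a'$, then $|a-a'|^2\leq4\kappa(\Gamma(\nu)+1)$.
\end{lemma}

\begin{proof}
Take a unit vector $v$ and let $X(y)=\langle v,y-a\rangle$. By Hoeffding's lemma $\int e^{tX}d\pi\leq e^{t^2/2}$ for all $t$, and so $\int e^{X^2/4}d\pi\leq\sqrt2$. The variational formula for entropy gives $\frac14\int X^2d\nu\leq\Gamma(\nu)+\ln\sqrt2$. It remains to note that $\langle v,a'-a\rangle^2\leq\int X^2d\nu'\leq\kappa\int X^2d\nu$.
\end{proof}

\section{Sparsity of the derivatives}\label{sec:sparse}

A subcube of codimension $k$ occupies a fraction of roughly $2^{-C}$ of a typical $J_{C/k}$-fibre which meets it. In this section we show that the sets $B_\bi$ with $|\bi|\leq d$ are locally at least as thin, although for $|\bi|<d$ their measures may be far larger than $2^{-k}$.

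\begin{defn}
Write $b_\bi=E_{J_{C/k}}\one_{B_\bi}$. We say that $f$ is \emph{$r$-sparse} if for every fixed $\eps\in(0,1)$, uniformly in $C\in[\sqrt\ell,\ell]$,
\[
\sum_{\bi\in[n]_r}\EX\Big[b_\bi\one\{b_\bi>2^{-(1-\eps)C}\}\Big]
=o\Big(\sum_{\bi\in[n]_r}\mu(B_\bi)\Big).
\]
\end{defn}

Let $W:=\bW^{\geq d}(f)$ and $S_r:=r!\sum_{\bi\in[n]_r}\mu(B_\bi)$, so that $S_1=\Inf(f)$. Throughout this section we assume
\begin{equation}\label{eq:standing}
W>0,\qquad\MaxInf_d(f)\leq2^{-k},\qquad S_d=O(k^dW).
\end{equation}
For fixed $\eta\in(0,1]$ put $\eta'=\eta/(1+\eta)$ and
\[
\Psi_r(s):=r!\sum_{\bi\in[n]_r}\EX\,(E_{J_s}\one_{B_\bi})^{1+\eta}.
\]
Lemma~\ref{lem:hyper} and \eqref{eq:compare} give, uniformly in $s\in[0,1]$,
\begin{equation}\label{eq:top}
\Psi_d(s)=O\big(k^d2^{-\eta'sk}W\big).
\end{equation}

\begin{prop}\label{prop:gap}
We have $\sum_{d\leq|\bj|\leq k/5}\ff(\bj)^2=o(W)$.
\end{prop}

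\begin{proof}
Take $\eta=1$ and $s=\frac12$. Since $|\partial_\bi f|\leq\one_{B_\bi}$,
\[
\sum_{\bj}\binom{|\bj|}d2^{d-|\bj|}\ff(\bj)^2
=\sum_{\bi\in[n]_d}\EX(E_{J_{1/2}}\partial_\bi f)^2=O(k^d2^{-k/4}W).
\]
Multiply by $2^{k/5}$.
\end{proof}

\begin{prop}\label{prop:sparse}
If in addition $\Var f=O(W)$, then $f$ is $r$-sparse for every $r\in[d]$.
\end{prop}

\begin{proof}
By \eqref{eq:compare}, $S_r$ has the order of $\sum_\bj\binom{|\bj|}r\ff(\bj)^2$. The terms with $|\bj|\leq k$ contribute $O(k^r\Var f)$ and the others contribute $O(k^{r-d}S_d)$. Together with Proposition~\ref{prop:gap}, this shows that $S_r$ has order exactly $k^rW$.

We claim that for $r<d$,
\begin{equation}\label{eq:ode}
-\Psi_r'(s)\leq\Psi_{r+1}(s)\qquad\text{and}\qquad\Psi_r(1)=O(W).
\end{equation}
Let $q=1+\eta$. Given $J$ and $i\notin\bi$, write $E_{J\setminus\{i\}}\one_{B_\bi}=m+x_ih$, where $m=E_{J\cup\{i\}}\one_{B_\bi}$. By \eqref{eq:boundary}, $|h|\leq E_J\one_{B_{\bi\cup\{i\}}}$. Also $|h|\leq m$, and when $m>0$,
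\[
E_i(m+x_ih)^q-m^q=m^q\psi_q(h/m)\leq|h|^q.
\]
The first part of \eqref{eq:ode} now follows from \eqref{eq:russo}.

For the second part let $V=\{i\colon\Inf_i(f)\geq k^{-d/\eta}\}$, a set of size $k^{O(1)}$. If $\bi\not\subseteq V$, then $\mu(B_\bi)^\eta=O(k^{-d})$, so such sets contribute $O(k^{-d}S_r)=O(W)$ to $\Psi_r(1)$. The remaining sets contribute at most a constant times
\[
\sum_{\bj}\binom{|\bj\cap V|}r\ff(\bj)^2\leq2^d\Var f+2^d|V|^d2^{-k},
\]
because $\binom tr\leq2^d\big(1+\binom td\big)$. If $V$ is non-empty, then $\Var f\geq k^{-d/\eta}$, so the right-hand side is $O(W)$. This proves \eqref{eq:ode}.

Starting from \eqref{eq:top} and integrating \eqref{eq:ode} over $[s,1]$, we get by downward induction on $r$ that $\Psi_r(s)=O\big((k^r2^{-\eta'sk}+1)W\big)$. Take $\eta=\eps$ and $s=C/k$. The sum in the definition of sparsity is at most
\[
2^{\eps(1-\eps)C}\Psi_r(C/k)=O\big(k^r2^{-\eps^3C/(1+\eps)}+k^\eps\big)W=o(k^rW).\qedhere
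\]
\end{proof}

\section{An isoperimetric inequality for sparse functions}\label{sec:iso}

\begin{defn}
A differentiable concave function $\Phi$ on $[0,1]$ with $\Phi(0)=\Phi(1)=0$ is \emph{admissible} if there is a constant $L\geq1$ such that for all $y,z\in[0,1]$,
\[
\Delta(y,z):=\Phi(z)+\Phi'(z)(y-z)-\Phi(y)\leq\min\{|y-z|,\ L(y-z)^2\}.
\]
\end{defn}

An example is $z(1-z)$. An admissible function is $1$-Lipschitz, since $\Phi'(0)=\Delta(1,0)$ and $-\Phi'(1)=\Delta(0,1)$. For a random variable $Z\in[0,1]$ we have
\begin{equation}\label{eq:breg}
\Phi(\EX Z)-\EX\Phi(Z)=\EX\Delta(Z,\EX Z)\leq L\Var Z.
\end{equation}

\begin{theorem}\label{thm:iso}
Let $f$ be non-constant and $1$-sparse. Put $u=(1+f)/2$ and $I=\Inf(f)$. For every fixed admissible $\Phi$ and fixed $c>0$,
\[
\EX\,\Phi(E_{J_{c/k}}u)\leq(1+o(1))\frac I{2k}.
\]
\end{theorem}

The proof occupies this section. Fix $\eps\in(0,\frac1{10})$, and then a constant $D\geq c$ which is large in terms of $\eps$ and $L$. Put $\alpha=D^{-30}$. We take $k$ large in terms of all of these. Constants in $O(\cdot)$ are absolute in this section, unless a subscript says otherwise.

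\subsection{Smoothing and the choice of a scale}
Let $\rho=1-\frac1{Dk}$ and
\[
G=T_\rho u,\qquad G_j=\partial_jG,\qquad G_{ij}=\partial_i\partial_jG,\qquad w_j=G_j^2 .
\]
Then $w_j\leq|G_j|\leq\frac12T_\rho\one_{B_j}$, so that $\sum_j\EX|G_j|\leq I/2$. Moreover,
\begin{equation}\label{eq:smooth}
\EX|G-u|\leq\frac I{2Dk},\qquad\sum_jw_j\leq Dk\ \text{ pointwise},\qquad
\sum_{i,j}\EX G_{ij}^2\leq\frac{DkI}4 .
\end{equation}
The first bound holds because the noise flips each bit with probability $\frac1{2Dk}$. The second is Bessel's inequality for $u$ under the product measure with mean $\rho x$, which gives $\sum_jG_j(x)^2\leq\rho^2/(1-\rho^2)$. The third follows from Parseval's identity and $t\rho^t\leq Dk$.

Given $J$ and a fibre, put $m_j=E_Jw_j$. If $m_j>0$, let $\nu_j$ be the probability measure on the fibre with density $w_j/m_j$. Let $(a_{ji})_{i\in J}$ be its mean vector and let $\Gamma_j=\Gamma(\nu_j)$. If $m_j=0$, set $a_{ji}=\Gamma_j=0$. As $w_j$ does not depend on $x_j$, we have $a_{jj}=0$ when $j\in J$, and $m_j$, $\Gamma_j$ and the other $a_{ji}$ do not depend on whether $j\in J$.

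\begin{prop}\label{prop:scale}
There is $C\in[\sqrt\ell,\ell]$ such that for $J=J_{C/k}$,
\[
\sum_j\EX[m_j\Gamma_j]\leq\frac{2DCI}{\ln\ell},\qquad
\sum_j\EX\Big[m_j\sum_{i\in J}a_{ji}^2\Big]\leq DCI.
\]
\end{prop}

\begin{proof}
For $J=J_s$ define
\[
F(s)=\sum_j\EX[m_j\KL(\nu_j\|\mu)]=\sum_j\EX[w_j\ln w_j-m_j\ln m_j].
\]
The log-Sobolev inequality on the fibres and \eqref{eq:smooth} give $F(s)\leq sDkI/2$. By \eqref{eq:KL}, the second bound therefore holds for every $C$.

For $i\in J$ we have $E_{J\setminus\{i\}}w_j=m_j(1+a_{ji}x_i)$. So \eqref{eq:russo} gives $sF'(s)=\sum_j\EX[m_j\sum_{i\in J}\phi(a_{ji})]$, and by \eqref{eq:KL},
\[
F(s)-sF'(s)=\sum_j\EX[m_j\Gamma_j].
\]
Since $(F-sF')/s^2=-(F/s)'$, we obtain
\[
\int_{\sqrt\ell/k}^{\ell/k}\frac{F(s)-sF'(s)}s\,\frac{ds}s\leq DkI .
\]
The interval has $ds/s$-measure $\frac12\ln\ell$, so a suitable $s=C/k$ exists.
\end{proof}

From now on $C$ is this number and $J=J_{C/k}$. Note that $C\to\infty$.

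\subsection{Regular variables}
Given $J$ and a fibre, call $j$ \emph{regular} if
\begin{enumerate}[label=(\textbf{R\arabic*})]
\item\label{r1} $0<m_j\leq2^{1-(1-\eps)C}$;
\item\label{r2} $\Gamma_j\leq C/\sqrt{\ln\ell}$;
\item\label{r3} $\sum_ia_{ji}^2\leq D^3C$;
\item\label{r4} $\sum_{i\colon|a_{ji}|<2\alpha}a_{ji}^2\leq C/D^2$.
\end{enumerate}

\begin{prop}\label{prop:regular}
We have $\sum_j\EX[m_j\one\{j\text{ is not regular}\}]=O(I/D^2)$.
\end{prop}

\begin{proof}
Let $t=2^{-(1-\eps)C}$ and $b_j=E_J\one_{B_j}$. As $m_j\leq T_\rho b_j$,
\[
m_j\one\{m_j>2t\}\leq2(m_j-t)_+\leq2T_\rho\big(b_j\one\{b_j>t\}\big).
\]
By sparsity, failures of \ref{r1} contribute $o(I)$. By Proposition~\ref{prop:scale} and Markov's inequality, failures of \ref{r2} contribute $o(I)$ and failures of \ref{r3} contribute at most $I/D^2$.

It remains to treat \ref{r4}. For $i\in J$,
\begin{equation}\label{eq:drift}
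m_j|a_{ji}|=|E_J\partial_iw_j|\leq2E_J|G_{ij}G_j| .
\end{equation}
Let $\beta=D^{-12}$. Splitting according to the size of $G_j$, we get for $j$ satisfying \ref{r3} that
\begin{align*}
m_j\sum_{i\colon|a_{ji}|<2\alpha}a_{ji}^2
\leq{}&4\alpha\sum_{i\in J}E_J\big[|G_{ij}|\one\{|G_j|>\beta\}\big]\\
&+2\sqrt{D^3C}\,E_J\Big[\Big(\sum_{i\in J}G_{ij}^2\Big)^{1/2}|G_j|\one\{|G_j|\leq\beta\}\Big].
\end{align*}
Sum over $j$ and take expectations. In the first term we may replace $|G_{ij}|$ by $|G_i|$, because $|G_{ij}|\leq E_j|G_i|$ and $G_j$ does not depend on $x_j$. By \eqref{eq:smooth}, at each point at most $Dk/\beta^2$ indices satisfy $|G_j|>\beta$. So the first term gives at most $2\alpha DCI/\beta^2$. By the Cauchy--Schwarz inequality, the second gives at most
\[
2\sqrt{D^3C}\,(DCI/4)^{1/2}(\beta I/2)^{1/2}.
\]
Both quantities are $O(CI/D^4)$, and Markov's inequality finishes the proof.
\end{proof}

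The next proposition is what forces the variables to form clusters.

\begin{prop}\label{prop:link}
Let $i,j\in J$ be regular, with $|a_{ji}|\geq\alpha$. Then $m_i\geq\alpha^2m_j/4$. If also $m_i\leq e^{D^3}m_j$, then, uniformly in such pairs,
\[
\sum_{i'\in J\setminus\{i,j\}}(a_{ji'}-a_{ii'})^2=o(C).
\]
\end{prop}

\begin{proof}
By \eqref{eq:drift} and the Cauchy--Schwarz inequality, $E_JG_{ij}^2\geq\alpha^2m_j/4$. Pointwise we have $G_{ij}^2\leq E_jw_i$ and $G_{ij}^2\leq E_iw_j$. The first of these gives the first claim.

Let $\nu'$ be the probability measure on $\{-1,1\}^{J\setminus\{i,j\}}$ with density proportional to $G_{ij}^2$. The marginals of $\nu_i$ and $\nu_j$ on this cube have densities $E_jw_i/m_i$ and $E_iw_j/m_j$. So $\nu'$ is at most $4e^{D^3}/\alpha^2$ times each of them. By Lemma~\ref{lem:close} and \ref{r2}, the mean vectors of both marginals are within $o(\sqrt C)$ of that of $\nu'$.
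\end{proof}

\subsection{Clusters}
We make three further independent random choices. Let $\theta$ be uniform in $[\alpha,2\alpha]$, let $\xi$ be uniform in $[0,1]$, and let $K$ contain each element of $J$ independently with probability $D/C$. Thus $K$ is distributed as $J_{D/k}$. For regular $j\in J$ define its \emph{neighbourhood} and \emph{level} by
\[
N(j)=\{i\in J\colon|a_{ji}|\geq\theta\},\qquad
\lambda(j)=\lfloor D^{-3}\ln m_j+\xi\rfloor .
\]
Call $j\in K$ \emph{good} if it is regular and
\begin{enumerate}[label=(\textbf{G\arabic*})]
\item\label{g1} $\lambda(i)\geq\lambda(j)$ for all regular $i\in N(j)$;
\item\label{g2} $|N(j)\cap K|\leq D^{66}$;
\item\label{g3} $N(i)\cap K\subseteq N(j)\cup\{j\}$ for all regular $i\in N(j)\cap K$ with $\lambda(i)=\lambda(j)$.
\end{enumerate}

\begin{prop}\label{prop:good}
We have $\EX\sum_{j\in K}m_j\one\{j\text{ is not good}\}=O\big(\frac I{Dk}\big)$.
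\end{prop}

\begin{proof}
Neither $m_j$ nor the regularity of $j$ depends on whether $j\in K$, an event of probability $D/k$. So irregular variables contribute $O(I/(Dk))$, by Proposition~\ref{prop:regular}. Since $\EX\sum_{j\in K}m_j\leq DI/k$, it suffices to show the following. Given $J$, the fibre, and that a regular $j$ lies in $K$, each of the three conditions fails with probability at most $D^{-2}$.

By Proposition~\ref{prop:link}, \ref{g1} fails with probability at most $D^{-3}\ln(4/\alpha^2)$. By \ref{r3}, at most $D^{63}C$ indices $i$ have $|a_{ji}|\geq\alpha$, so Markov's inequality handles \ref{g2}.

If \ref{g3} fails, there are distinct $i,i'\in K\setminus\{j\}$ such that $i$ is regular, $|a_{ji}|\geq\alpha$, $m_i\leq e^{D^3}m_j$ and $|a_{ji'}|<\theta\leq|a_{ii'}|$. There are $O_D(C)$ candidates for $i$, and for each of them $O_D(C)$ candidates for $i'$. For one pair the probability is at most
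\[
(D/C)^2\,|a_{ji'}-a_{ii'}|/\alpha .
\]
By Proposition~\ref{prop:link} and the Cauchy--Schwarz inequality, the sum over $i'$ is $o(1/C)$. So the sum over all pairs is $o(1)$.
\end{proof}

For good $i$ and $j$ write $j\preceq i$ if either $\lambda(j)<\lambda(i)$, or $\lambda(j)=\lambda(i)$ and $i\in N(j)\cup\{j\}$. By \ref{g3} this is a preorder. We call its equivalence classes \emph{clusters}, and list them as $K_1,\dots,K_M$ in an order which extends $\preceq$. Put
\[
U_h=K\setminus(K_1\cup\dots\cup K_h).
\]
Conditions \ref{g2} and \ref{g1} give
\begin{equation}\label{eq:clusters}
|K_h|\leq D^{66}+1,\qquad N(j)\cap K\subseteq U_{h-1}\quad\text{for }j\in K_h .
\end{equation}
The clusters are determined by $J$, the fibre, $\theta$, $\xi$ and $K$. Given these data, the bits in $J$ are still uniform and independent.

\subsection{Revealing the clusters}
For $j\in K_h$ let $v_j=E_{U_{h-1}}w_j$. We show that $v_j$ is usually tiny. Set $t=2^{-(1-4\eps)D}$.

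\begin{prop}\label{prop:tail}
We have $\EX\sum_{j\text{ good}}(v_j-t)_+=O\big(\frac I{\eps Dk}\big)$.
\end{prop}

\begin{proof}
By \eqref{eq:clusters} and Jensen's inequality, we may replace $v_j$ by $\tilde v_j=E_{N(j)\cap K}w_j$, and then sum over all regular $j\in K$. Condition on $J$, the fibre, $\theta$, and on a regular $j$ lying in $K$. It is enough to show that the conditional expectation of $(\tilde v_j-t)_+$ is $O(m_j/(\eps D^2))$.

Let $n_j=E_{N(j)}w_j$ and $\mathcal A=\{n_j>2^{-(1-2\eps)C}\}$. This event depends only on the bits outside $N(j)$, and it contributes at most $E_J[n_j\one_{\mathcal A}]=m_j\nu_j(\mathcal A)$. The function $n_j/m_j$ is the density of the marginal of $\nu_j$ on $J\setminus N(j)$. Hence \eqref{eq:KL}, \ref{r2} and \ref{r4} give
\[
\int\ln(n_j/m_j)\,d\nu_j\leq\Gamma_j+\sum_{i\notin N(j)}a_{ji}^2\leq2C/D^2 .
\]
The negative part of the integrand has integral at most $1/e$. On $\mathcal A$ the integrand exceeds $(\eps C-1)\ln2$, by \ref{r1}. Therefore $\nu_j(\mathcal A)=O(1/(\eps D^2))$.

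Outside $\mathcal A$ we use $(\tilde v_j-t)_+\leq t^{-\eps}\tilde v_j^{1+\eps}$. Apply Lemma~\ref{lem:hyper} on the cube $\{-1,1\}^{N(j)}$, with $s=D/C$ and $\eta=\eps$. It bounds the contribution by
\[
t^{-\eps}\,2^{-(1-2\eps)D\eps/(1+\eps)}\,m_j\leq2^{-\eps^2D}m_j\leq m_j/D^2.\qedhere
\]
\end{proof}

The sharp constant enters through the following lemma.

\begin{lemma}\label{lem:jump}
Let $Z$ be a $[0,1]$-valued function on a cube, with $\Var Z\leq2^{\eps D}t$. Then
\[
\Phi(\EX Z)-\EX\Phi(Z)\leq\frac{1+O(\eps)}D\sum_j\EX|\partial_jZ| .
\]
\end{lemma}

\begin{proof}
Let $Y=|Z-\EX Z|$, $\zeta=2^{-\eps D}$ and $R=\sum_j\EX|\partial_jZ|$. Considering the cases $Y\geq\zeta/\eps$ and $Y<\zeta/\eps$, we get
\[
\Delta(Z,\EX Z)\leq\frac{(Y-\zeta)_+}{1-\eps}+\frac{L\zeta}\eps Y .
\]
Here $\EX Y\leq R$ and $L\zeta/\eps\leq\eps/D$. For $y\geq\zeta$, Chebyshev's inequality gives $\mu(Y>y)\leq2^{-(1-7\eps)D}$. So by the edge-isoperimetric inequality,
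\[
(1-7\eps)D\int_\zeta^1\mu(Y>y)\,dy\leq\sum_j\int_0^1\EX|\partial_j\one_{\{Y>y\}}|\,dy
=\sum_j\EX|\partial_jY|\leq R .
\]
The integral on the left equals $\EX(Y-\zeta)_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $Z_h=E_{U_h}G$, so that $Z_0=E_KG$. We have
\[
\EX\Phi(Z_0)=\EX\sum_{h=1}^M\big(\Phi(Z_{h-1})-\Phi(Z_h)\big)
+\EX\big(\Phi(Z_M)-\Phi(G)\big)+\EX\Phi(G).
\]
Since $\Phi(u)=0$, the last term is at most $\EX|G-u|=O(I/(Dk))$. The set $U_M$ consists of the elements of $K$ which are not good. So by \eqref{eq:breg}, the Poincar\'e inequality and Proposition~\ref{prop:good}, the middle term is $O(LI/(Dk))$.

Consider the $h$-th summand, and fix the bits outside $U_{h-1}$. Then $Z_h$ is a function of the bits in $K_h$, with mean $Z_{h-1}$ and derivatives $E_{U_h}G_j$. Its variance is at most $\Sigma_h:=\sum_{j\in K_h}v_j$. If $\Sigma_h\leq2^{\eps D}t$, then Lemma~\ref{lem:jump} bounds the conditional expectation of the summand by
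\[
\frac{1+O(\eps)}D\sum_{j\in K_h}E_{U_{h-1}}|G_j| .
\]
Otherwise, by \eqref{eq:clusters}, the terms with $v_j\leq2t$ make up at most half of $\Sigma_h$. Then \eqref{eq:breg} gives the bound $L\Sigma_h\leq4L\sum_{j\in K_h}(v_j-t)_+$.

Sum over $h$, and use Proposition~\ref{prop:tail} together with $\EX\sum_{j\in K}|G_j|\leq\frac{DI}{2k}$. This gives
\[
\EX\Phi(E_KG)\leq\Big(1+O(\eps)+O\Big(\frac L{\eps D}\Big)\Big)\frac I{2k}.
\]
By \eqref{eq:smooth}, the same bound holds with $u$ in place of $G$. By concavity, $\EX\Phi(E_{J_s}u)$ increases with $s$, and $c\leq D$. Let $k\to\infty$, then $D\to\infty$, and then $\eps\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first prove the dimension-free statement.

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Suppose that one of the inequalities fails by a fixed factor along a sequence of functions. Then \eqref{eq:standing} holds, by \eqref{eq:compare}. (For \eqref{eq:C}, note that $W/4\leq p\ln(1/p)\leq W/2$ when $d=1$.) So it suffices to consider sequences satisfying \eqref{eq:standing}.

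\emph{Step 1: the case $\Var f=O(W)$.} By Proposition~\ref{prop:sparse}, $f$ is $r$-sparse for all $r\in[d]$. For $\Phi(z)=z(1-z)$, Proposition~\ref{prop:gap} gives
\[
\EX\Phi(E_{J_{c/k}}u)=\frac14\sum_\bj\Big(1-\big(1-\tfrac ck\big)^{|\bj|}\Big)\ff(\bj)^2
\geq\frac14\big(1-e^{-c/5}-o(1)\big)W .
\]
As $c$ is arbitrary, Theorem~\ref{thm:iso} yields
\begin{equation}\label{eq:first}
S_1=\sum_\bj|\bj|\ff(\bj)^2\geq(1-o(1))\frac k2W .
\end{equation}
By Jensen's inequality,
\[
d!\sum_{\bi\in[n]_d}\Inf_\bi(f)\geq\sum_{|\bj|\geq d}(|\bj|-d)^d\ff(\bj)^2
\geq W\Big(\frac{S_1-d\Var f}W\Big)^d ,
\]
which proves \eqref{eq:A}.

Next let $r<d$ and $\bi\in[n]_r$. Apply the edge-isoperimetric inequality to $B_\bi$ on the fibres of $J_{C/k}$, with $C=\ell$. Using \eqref{eq:boundary}, we get
\[
\frac C{2k}\sum_{i\notin\bi}\mu(B_{\bi\cup\{i\}})\geq\EX\Big[b_\bi\log_2\frac1{b_\bi}\Big]
\geq(1-\eps)C\,\EX\Big[b_\bi\one\{b_\bi\leq2^{-(1-\eps)C}\}\Big].
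\]
Summing over $\bi$ and using $r$-sparsity gives $S_{r+1}\geq(2-o(1))kS_r$. With \eqref{eq:first} and \eqref{eq:compare}, this proves \eqref{eq:B}.

Consequently, for every fixed $A$, both \eqref{eq:A} and \eqref{eq:B} hold uniformly over functions with $\Var f\leq A\bW^{\geq d}(f)$.

\emph{Step 2: the general case.} Let $g$ be given by Theorem~\ref{thm:KS}, and let $V$ be the set of variables on which it depends. For $y\in\{-1,1\}^V$ let $f_y$ be the corresponding restriction of $f$. If $\bi$ is disjoint from $V$, then $\Inf_\bi(f)=\EX_y\Inf_\bi(f_y)$, and likewise for $\JInf_\bi$. In particular $\MaxInf_d(f_y)\leq2^{|V|-k}$. Moreover,
\[
\EX_y\Var f_y\leq\|f-g\|_2^2\leq C_dW,\qquad
\EX_y\bW^{\geq d}(f_y)\geq\bW^{\geq d+|V|}(f)=(1-o(1))W,
\]
where the last step is Proposition~\ref{prop:gap}. Those $y$ with $\Var f_y>A\bW^{\geq d}(f_y)$ contribute at most $C_dW/A$ to the second expectation. Apply Step 1 to the other restrictions, average over $y$, and let $A\to\infty$.

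\emph{Step 3: proof of \eqref{eq:C}.} Now $d=1$ and $W=\Var f$. Let $\Theta(z)=\bar z\ln(1/\bar z)$, where $\bar z=\max\{z,1-z\}$, so that $\Theta(\EX u)=p\ln(1/p)$. Fix $\omega\in(0,\frac1{10})$. Define $\Phi$ by replacing $\Theta$ on $[\frac12-\omega,\frac12+\omega]$ with the symmetric parabola tangent to it at both ends. Then $\Phi$ is concave, $\Phi'$ is Lipschitz, and $\Phi\geq(1-O(\omega))\Theta$.

To see that $\Phi$ is admissible we need $\Delta(y,z)\leq|y-z|$. By symmetry and by convexity in $y$, it is enough to check that $\chi(z):=1-z-\Delta(1,z)$ is non-negative. We have $\chi(0)=\chi(1)=0$ and $\chi'(z)=-1-(1-z)\Phi''(z)$. On the left interval $\Phi''=-1/(1-z)$, so $\chi'=0$. On the middle one $\Phi''\leq-(1-\ln2)/\omega$, so $\chi'>0$. On the right one $\Phi''=-1/z$, so $\chi'<0$. Hence $\chi\geq0$.

By \eqref{eq:breg}, Theorem~\ref{thm:iso} and Proposition~\ref{prop:gap},
\begin{align*}
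\Phi(\EX u)&\leq\EX\Phi(E_{J_{c/k}}u)+\frac L4\sum_{\bj\neq\varnothing}\big(1-\tfrac ck\big)^{|\bj|}\ff(\bj)^2\\
&\leq(1+o(1))\frac{\Inf(f)}{2k}+L\big(e^{-c/5}+o(1)\big)\frac W4 .
\end{align*}
Recall that $W/4\leq\Theta(\EX u)$. Let $k\to\infty$, then $c\to\infty$, and then $\omega\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of the lower bound in Theorem~\ref{thm:mean}]
If $\MaxInf_d(f)$ is at least $(2d\log_2n/n)^d$, there is nothing to prove. Otherwise apply Theorem~\ref{thm:free} with
\[
k=d\log_2\frac n{2d\log_2n}=(1-o(1))\,d\log_2n,
\]
and use $d!\binom nd\leq n^d$.
\end{proof}

\begin{remark}\label{rem:FS}
For $d=1$, the bound on $\MaxInf_1(f)$ was used only to obtain \eqref{eq:top}. By Jensen's inequality, \eqref{eq:top} also follows from the weaker assumption $\sum_i\Inf_i(f)^2\leq2^{-k}\Inf(f)$. Since $\Inf(f)\geq\Var f$, we conclude that
\[
\Inf(f)\geq\Big(\frac12-o(1)\Big)\Var(f)\log_2\frac{\Var f}{\sum_i\Inf_i(f)^2}
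\]
as the ratio under the logarithm tends to infinity. Falik and Samorodnitsky \cite{FS} proved this with $\ln$ in place of $\log_2$, and conjectured it as stated but without the $o(1)$ term.
\end{remark}

\section{The hypertribe examples}\label{sec:ex}

We modify the hypertribes of \cite{P} in two ways. The tribes are slightly larger, which makes it unlikely that two of them are satisfied together. They are also graphs of polynomials, as in Reed--Solomon codes, so that the $d$-sets are covered almost evenly.

Let $w=\lceil d\log_2n\rceil$ and let $q$ be the largest prime not exceeding $n/w$. Then $q=(1+o(1))n/w$. Identify $wq$ of the variables with $[w]\times\mathbb F_q$, and ignore the others. The \emph{tribe} of a polynomial $P$ over $\mathbb F_q$ is the set $\{(z,P(z))\colon z\in[w]\}$. It is \emph{satisfied} if all its bits equal $1$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
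Take the $q^d$ tribes of polynomials of degree less than $d$. Let $H=1$ if one of them is satisfied, and $H=-1$ otherwise. Two tribes share fewer than $d$ points, and for $r\leq d$ an $r$-set lies in at most $q^{d-r}$ tribes. The expected number of satisfied tribes is $\lambda=q^d2^{-w}\leq w^{-d}=o(1)$. By Bonferroni's inequality $\PP(H=1)=\lambda-O(\lambda^2)$, so $\Var H=(4+o(1))\lambda$.

Fix $\bi\in[n]_r$ with $1\leq r\leq d$. Call a tribe \emph{live} if it meets $\bi$ and all its bits outside $\bi$ equal $1$. If the restriction of $H$ to $\bi$ depends on all its variables, then the live tribes cover $\bi$. In that case, for some $t\geq1$, there is a partition of $\bi$ into $t$ parts which lie in $t$ distinct live tribes. For a given partition there are at most $q^{dt-r}$ choices of the tribes, and each choice is live with probability $O(2^{-tw})$. So partitions into $t$ parts contribute probability $O(\lambda^tq^{-r})$.

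In particular $|\hat H(\bi)|\leq\JInf_\bi(H)=O(\lambda q^{-r})$. The Fourier weight on each level $r\in[d-1]$ is therefore $O(n^r\lambda^2q^{-2r})=o(\lambda)$, and
\[
\bW^{\geq d}(H)=(4+o(1))\lambda .
\]
Now let $r=d$. At most one tribe contains $\bi$, and it is live with probability $2^{d-w}=2^d\lambda q^{-d}$. Hence
\[
\JInf_\bi(H)\leq(2^d+o(1))\lambda q^{-d}.
\]
The probability that this tribe and another one are both live is $O(q^{d-1}2^{-2w})=o(\lambda q^{-d})$. If it is the only live tribe, then the restriction of $H$ to $\bi$ is a constant or an AND function, so $|\partial_\bi H|\leq2^{1-d}$. Thus
\[
\Inf_\bi(H)\leq(4^{1-d}2^d+o(1))\lambda q^{-d}.
\]
Divide both bounds by $\bW^{\geq d}(H)$ and substitute $1/q=(1+o(1))\,d\log_2n/n$.
\end{proof}

For suitable $n$, ordinary tribes attain the bound of Theorem~\ref{thm:mean}. The following variant works for all large $n$ and has the prescribed mean.

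\begin{proof}[Proof of sharpness in Theorem~\ref{thm:mean}]
Let $w=\lceil\log_2n\rceil$ and list the $q^2$ tribes of affine polynomials, ordered by slope. Let $H_t=1$ if one of the first $t$ tribes is satisfied, and $H_t=-1$ otherwise. Suppose $t=O(2^w)$. Every variable lies in at most $\lceil t/q\rceil=O(w)$ of these tribes. So every tribe meets $O(w^2)$ others, each in one point. By the inequalities of Harris and Janson \cite{AS}, for any $t'$ of these tribes, the probability that none is satisfied lies between
\[
(1-2^{-w})^{t'}\qquad\text{and}\qquad\exp\big(-t'2^{-w}+O(tw^24^{-w})\big).
\]
It therefore equals $\exp(-t'2^{-w})+o(1)$.

Take the least $t$ with $\PP(H_t=-1)\leq p$. Then $t2^{-w}\to\ln(1/p)$ and $\PP(H_t=-1)\geq p-2^{-w}$. If flipping $x_j$ changes $H_t$, then some tribe containing $j$ has all its other bits equal to $1$, and no tribe disjoint from it is satisfied. These two events are independent, so
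\[
\Inf_j(H_t)\leq\lceil t/q\rceil\,2^{1-w}(p+o(1))=(2+o(1))\,p\ln\frac1p\cdot\frac{\log_2n}n .
\]
Finally, change $H_t$ on a set of measure at most $2^{-w}\leq1/n$, so that it equals $-1$ at exactly $\lceil p2^n\rceil$ points. This changes each influence by at most $2/n$, which is negligible. For $p=\frac12$ the resulting function is exactly balanced.
\end{proof}

\end{document}
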